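\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cx}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Hq}{{\mathbb H}}
\newcommand{\Cn}{{\mathcal C}}
\newcommand{\Ac}{{\mathcal A}}
\newcommand{\Fr}{{\mathcal F}}

\begin{document}

\title[Complete quaternion-K\"ahler thickenings]{Complete quaternion-K\"ahler
thickenings of Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Bielawski extended every real-analytic Riemannian metric on a manifold $X$ to an
$SO(3)$-invariant hyperk\"ahler metric near $X$ in $TX\otimes\R^3$. We show that
this germ belongs to a family of quaternion-K\"ahler metrics, exactly one for each
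value of the scalar curvature. We then prove a global theorem: if $X$ is compact
and the scalar curvature is sufficiently negative, the germ extends to a complete
metric on all of $TX\otimes\R^3$. In particular, every closed manifold is homotopy
equivalent to a complete quaternion-K\"ahler manifold. Finally, we give a sharp
curvature obstruction, which shows that the hyperk\"ahler member of the family
cannot in general be completed.
\end{abstract}

\maketitle

Let $(X,g)$ be a connected real-analytic Riemannian manifold of dimension $n$. A
neighbourhood of $X$ in $TX$ carries the adapted complex structure of
Lempert--Sz\H{o}ke \cite{LSz} and Guillemin--Stenzel \cite{GSt}, characterised by
the holomorphicity of the maps $s+iy\mapsto y\dot\gamma(s)$, $\gamma$ a geodesic.
R. Bielawski found its quaternionic counterpart. For metric connections his result
reads as follows.

\begin{theorem}[\cite{Bi}]\label{old}
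The metric $g$ extends to a hyperk\"ahler metric on a $4n$-dimensional
neighbourhood of $X$, with an isometric action of $SO(3)$ which fixes $X$ and
rotates the complex structures.
\end{theorem}

This is a statement about a germ along $X$. For a compact Lie group with a
bi-invariant metric the germ is that of Kronheimer's complete metric \cite{Kr},
but we shall see that such behaviour is impossible in general. Our aim is a global
version of Theorem \ref{old} which holds for every compact $X$. It is obtained by
letting the scalar curvature vary.

By a {\em quaternion-K\"ahler manifold with parameter $\lambda\in\R$} we mean a
Riemannian manifold $(W^{4n},G)$ of scalar curvature $16n(n+2)\lambda$, with a
parallel bundle $Q$ of skew endomorphisms locally spanned by $I_1,I_2,I_3$
satisfying the quaternion relations. For $n=1$ we require, as usual, that $G$ is
Einstein and that its Weyl tensor vanishes on $Q$. Thus $\Hq P^n$, with sectional
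curvatures in $[1,4]$, has $\lambda=1$, and $\lambda=0$ means locally
hyperk\"ahler. A {\em $\lambda$-thickening} of $(X,g)$ is a connected manifold of
this kind with an action of $SO(3)$ preserving $G$ and $Q$, such that $(X,g)$ is a
component of the fixed point set and the action on $Q_x$, $x\in X$, is nontrivial.
Theorem \ref{old} provides a $0$-thickening. Our main result is:

\begin{theorem}\label{main}
Let $(X,g)$ be a compact real-analytic Riemannian manifold. There is
$\lambda_0<0$ such that, for every $\lambda\leq\lambda_0$, $(X,g)$ has a complete
$\lambda$-thickening, which is equivariantly diffeomorphic to $TX\otimes\R^3$.
\end{theorem}

These metrics and Bielawski's belong to one canonical family.

\begin{theorem}\label{local}
For every $\lambda\in\R$, a Riemannian manifold $(X,g)$ has a
$\lambda$-thickening if and only if it is real-analytic. Any two
$\lambda$-thickenings are equivariantly isometric near $X$, by an isometry which
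preserves $Q$ and is the identity on $X$. Over relatively compact open subsets of
$X$ the thickenings can be chosen to depend smoothly on $\lambda$.
\end{theorem}

A restriction on $\lambda$ in Theorem \ref{main} is unavoidable.

\begin{theorem}\label{obstruction}
If a compact $(X,g)$ has a complete $\lambda$-thickening with $\lambda\leq0$, then
the adapted complex structure exists on the tube of radius
$\pi/(4\sqrt{-\lambda})$ in $TX$ (on all of $TX$ if $\lambda=0$), and the
sectional curvatures of $g$ are at least $4\lambda$. This curvature bound is sharp.
\end{theorem}

We do not determine the best $\lambda_0$. For $\lambda>0$ a complete thickening is
compact, and so falls under the LeBrun--Salamon conjecture, proofs of which have
recently been announced \cite{HLW,OA}. Theorem \ref{main} shows how different the
negative case is.

\begin{corollary}\label{topology}
Every closed connected $n$-manifold, $n\geq2$, is homotopy equivalent to a
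complete $4n$-manifold with holonomy $Sp(n)Sp(1)$ which is not locally symmetric.
For each $n\geq4$, every finitely presented group is the fundamental group of such
a manifold.
\end{corollary}

Let us compare this with earlier work. Feix \cite{Fe} and Kaledin \cite{Ka}
thicken a real-analytic K\"ahler manifold to a hyperk\"ahler one with a circle
action. Bor\'owka and Calderbank \cite{BC} extended their construction to
quaternionic manifolds, and Bor\'owka \cite{Bo} classified the
quaternion-K\"ahler germs along a maximal fixed submanifold of a circle action.
All of these results are local. After restriction to a circle in $SO(3)$, the
germs of Theorem \ref{local} are of the type studied there; what that theorem adds
is the larger symmetry and the classification by $g$ alone.

Complete quaternion-K\"ahler metrics of negative scalar curvature are known from
homogeneous spaces and their quotients (e.g.\ \cite{Ga}), from deformations of
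quaternionic hyperbolic space \cite{Le,Biq}, from the $c$-map (see \cite{CRT} and
the references there), and from hyperk\"ahler manifolds with integral K\"ahler
forms \cite{Co}. As far as we know, none of these constructions allows one to
prescribe the topology freely. The closest analogue of Theorem \ref{main} seems to
be Sz\H{o}ke's family of complete K\"ahler--Einstein metrics on Grauert tubes
\cite{Sz}.

The proof rests on an elliptic equation on $S^2$ whose solutions are the twistor
lines. It modifies Bielawski's gluing by the geodesic flow. We recover the metric
through Swann's bundle \cite{Sw} and, as in LeBrun's work \cite{Le}, we find
infinity where the twistor lines become tangent to the contact distribution. The
essential step, in section \ref{flat}, is to show that for flat $X$ the whole
family of lines stays nondegenerate up to and including this boundary. Since
letting $\lambda\to-\infty$ amounts to magnifying $X$, the general case is then a
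perturbation of the flat one. In section \ref{unique} we also prove that
Bielawski's hypercomplex structure for a non-metric connection is unique.

\section{Twistor lines\label{lines}}

We extend the dot and cross products complex-bilinearly and put
$$\Cn=\{z\in\cx^3\setminus0;\ z\cdot z=0\},\qquad |z|^2=z\cdot\bar z .$$
Functions on $\Cn$ homogeneous of degree $d$ are sections of ${\mathcal O}(2d)$
over $\Cn/\cx^\ast=\cx P^1$, and the holomorphic ones are polynomials. The formula
$$z\times dz=\eta\, z$$
defines a holomorphic $1$-form $\eta$ of degree $1$, whose kernel is the radial
direction. The map $v=i\,z\times\bar z/|z|^2$ identifies $\cx P^1$ with the unit
sphere $S^2\subset\R^3$, and expanding the triple products gives
\begin{equation}
\bar\partial(iv)=z\,\bar\eta/|z|^2,\qquad \partial(iv)=-\bar z\,\eta/|z|^2.
\label{dv}
\end{equation}
The form $\eta\wedge\bar\eta/|z|^2$ is a constant multiple of the area form. We
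write $\langle\,\cdot\,\rangle$ for the mean value over $S^2$.

Let $M$ be a complexification of $X$ to which $g$ extends as a holomorphic metric,
and let $\tau$ be its conjugation. On the holomorphic cotangent bundle $T^\ast M$,
with canonical coordinates $(a,p)$, we have the $1$-form $\theta=p\cdot da$, the
function $h=\frac12g^{jk}p_jp_k$, and the geodesic vector field
$V=h_p\partial_a-h_a\partial_p$ with its local complex flow $\Gamma_t$.

Fix $c\in\R$. Consider a real $3\times3$ matrix $B$ and put
$$q=Bz,\qquad D=\bar z\cdot Bz.$$
We assume that $D$ has no zeros on $\Cn$. Let $\xi=(f,p):\Cn\to T^\ast M$ be a
smooth map, with $f$ of degree $0$, $p$ of degree $1$, and
$\xi(\bar z)=\tau\xi(z)$. We call $(B,\xi)$ a {\em line} if
\begin{equation}
\bar\partial\xi=V(\xi)\,\frac{\bar\eta}{D},\qquad q\cdot q+2c\,h(\xi)=0.
\label{line}
\end{equation}
For $c=0$ and $B=1$ this is a Dolbeault description of the real sections of
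Bielawski's twistor space.

For $y\in\Cn$ put
$$N_y=\{(q,\xi)\in\cx^3\times T^\ast M;\ q\cdot q+2ch(\xi)=0,\ y\cdot q\neq0\},
\qquad\beta_y=\frac{y\cdot(q\times dq)}{y\cdot q}.$$
Choose $y'$ with $y\times y'=y$ and set $q_1=y\cdot q$, $q_2=y'\cdot q$. Then
$q\cdot q=q_1q_3-q_2^2$ for a third linear coordinate $q_3$, so $(q_1,q_2,\xi)$
identifies $N_y$ with $\cx^\ast\times\cx\times T^\ast M$. Since
$\beta_y=dq_2-q_2\,dq_1/q_1$, the form $d(\beta_y+c\theta)$ is holomorphic
symplectic on $N_y$ whenever $c\neq0$.

Now suppose that we have a smooth family of lines, parameterised by a manifold
$W$. Then $q$ and $\xi$ are maps defined on $W\times\Cn$, and we define there the
complex $1$-form
\begin{equation}
\vartheta=\frac{\bar z\cdot(q\times dq)}{D}
+c\Bigl(\xi^\ast\theta-2h(\xi)\frac{\bar\eta}{D}\Bigr).\label{theta}
\end{equation}

\begin{lemma}\label{contact}
Near each point $(w_0,z_0)$ there is a smooth map $\Phi$ into $N_{\bar z_0}$,
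holomorphic in $z$, such that $\vartheta=\Phi^\ast(\beta_{\bar z_0}+c\theta)$ and
\begin{equation}
d\Phi=\bigl(dq,\ d\xi-V\bar\eta/D\bigr)\quad\text{at }(w_0,z_0).\label{dPhi}
\end{equation}
Moreover
$$\vartheta=\Theta\,\eta+\alpha\cdot z$$
for a real function $\Theta$ and an $\R^3$-valued $1$-form $\alpha$ on $W$.
\end{lemma}

\begin{proof}
Put $y_0=\bar z_0$ and $m=\frac12q\cdot q$. For fixed $q$, the form
$\eta/(y\cdot q)$ in the variable $y$ descends to a meromorphic $1$-form on
$\cx P^1$. Let $t(y,q)$ be its local primitive vanishing at $y_0$, and let
$T=t(\bar z,Bz)$. Then $dT=d_qt+\bar\eta/D$. Define
$$\Phi=(q,\xi'),\qquad\xi'=\Gamma_{-T}(\xi).$$
By \eqref{line}, $\Phi$ is holomorphic in $z$ and takes values in $N_{y_0}$.
Both $T$ and $d_qt$ vanish at $(w_0,z_0)$, which gives \eqref{dPhi}.

Since $L_V\theta=dh$ and $\theta(V)=2h$, we have
$$\xi^\ast\theta=\xi'^\ast\theta+T\,dh+2h\,dT.$$
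On the other hand, the derivative of $\beta_y$ in a direction $\dot y$ is
$$\frac{(y\times\dot y)\cdot\bigl(q\times(q\times dq)\bigr)}{(y\cdot q)^2}
=\eta(\dot y)\Bigl(\frac{dm}{y\cdot q}+2m\,d_q\frac1{y\cdot q}\Bigr),$$
so that $\beta_y-\beta_{y_0}=t\,dm+2m\,d_qt$. Therefore
$$\vartheta-\Phi^\ast(\beta_{y_0}+c\theta)=T\,d(m+ch)+2(m+ch)\,d_qt=0.$$

It follows that the component of $\vartheta$ along $\Cn$ is a holomorphic
$1$-form, and that its component along $W$ is holomorphic in $z$. By
\eqref{theta}, $\vartheta$ has degree $1$ and vanishes on radial vectors. Hence
the first component is a multiple of $\eta$, constant on $\Cn$, and the second is
linear in $z$. Finally, $z\mapsto\bar z$ pulls $\vartheta$ back to
$\bar\vartheta$, so $\Theta$ and $\alpha$ are real.
\end{proof}

We say that the family is {\em regular} if $\dim W=4n$ and
$\operatorname{Re}d\vartheta$ is nondegenerate on $W\times\Cn$. For $c\neq0$ this
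means precisely that the maps $\Phi$ are local diffeomorphisms.

\section{Quaternion-K\"ahler metrics\label{metrics}}

We recall some linear algebra. Call three nondegenerate $2$-forms
$\omega_1,\omega_2,\omega_3$ on a real vector space of dimension $4m$ a
{\em triple} if each $\omega_j+i\omega_k$, $j\neq k$, has rank at most $2m$. The
kernel of $\omega_j+i\omega_k$ is then complementary to its conjugate, so
$(\omega_j^{-1}\omega_k)^2=-1$. Consequently
$$I_1=\omega_3^{-1}\omega_2,\qquad I_2=\omega_1^{-1}\omega_3,\qquad
I_3=\omega_2^{-1}\omega_1$$
satisfy the quaternion relations, and $\omega_j=G(I_j\cdot,\cdot)$ for a single
nondegenerate symmetric form $G$. Rotating the triple does not change $G$, and
multiplying it by a constant multiplies $G$ by that constant. A triple of closed
forms on a manifold is a pseudo-hyperk\"ahler structure \cite[Lemma 6.8]{Hi}.

Given a family of lines with $\dim W=4n$, put $\hat W=W\times SO(3)\times\R_+$,
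with points $(w,O,r)$. Let $\mu$ be the Maurer--Cartan form,
$O^{-1}dO=\mu\times(\cdot)$, and define an $\R^3$-valued $1$-form on $\hat W$ by
$$\hat\vartheta=r\,(O^T\alpha-\Theta\mu).$$
For any $z_0\in\Cn$, the map $(w,O,r)\mapsto(w,rOz_0)$ is a diffeomorphism onto
$W\times\Cn$. It pulls $\eta$ back to $-r\mu\cdot z_0$, and hence $\vartheta$ to
$\hat\vartheta\cdot z_0$. Over the set $\{\Theta>0\}$ we can write
$$\hat\vartheta=-\rho\Ac,\qquad\rho=r\Theta,\qquad\Ac=\mu-O^T\alpha/\Theta .$$
Here $\Ac$ is a connection form on the trivial $SO(3)$-bundle. Its curvature has
components $F_1=d\Ac_1+\Ac_2\wedge\Ac_3$, etc., and
\begin{equation}
d\hat\vartheta_1=\bigl(-d\rho\wedge\Ac_1+\rho\,\Ac_2\wedge\Ac_3\bigr)-\rho F_1,
\quad\text{and cyclically.}\label{split}
\end{equation}
We regard $F$ as a form on $W$ by setting $O=1$. By \eqref{split}, the family is
regular over $\{\Theta>0\}$ if and only if every nonzero real linear combination
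of the $F_j$ is nondegenerate.

\begin{proposition}\label{qk}
Let $c\neq0$ and let the family be regular. Then the forms $d\hat\vartheta_j$
define a pseudo-hyperk\"ahler metric $\hat G$ on all of $\hat W$. On
$\{\Theta>0\}\subset W$ the forms $F_j/c$ are a triple. Its metric $G$ is
(possibly indefinite) quaternion-K\"ahler with parameter $\lambda=-c/4$, and
\begin{equation}
\hat G=\frac{d\rho^2}{\rho}+\rho\,|\Ac|^2-c\rho\,G.\label{cone}
\end{equation}
\end{proposition}

\begin{proof}
Take $z_0=e_j+ie_k$. Then $d\hat\vartheta_j+i\,d\hat\vartheta_k$ corresponds to
$d\vartheta$. Its real part is nondegenerate, and its rank is at most
$\dim_\cx N_y=2n+2$ by Lemma \ref{contact}. So the $d\hat\vartheta_j$ are a closed
triple.

Over $\{\Theta>0\}$ split $T\hat W={\mathcal V}\oplus{\mathcal H}$, where
${\mathcal V}$ is tangent to the fibres over $W$ and
${\mathcal H}=\ker d\rho\cap\ker\Ac$. The bracket in \eqref{split} is the standard
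triple on ${\mathcal V}$ in the coframe
$d\rho/\sqrt\rho,\ -\sqrt\rho\,\Ac_j$. Hence $F$ is a triple on ${\mathcal H}$,
formula \eqref{cone} holds, and the complex structures $\hat I_j$ of $\hat G$
preserve the splitting.

Since $\rho$ is constant along ${\mathcal H}$, the Koszul formula shows that, for
horizontal lifts $\tilde Y,\tilde Y'$, the ${\mathcal H}$-component of
$\hat\nabla_{\tilde Y}\tilde Y'$ is the lift of $\nabla_YY'$. The $\hat I_j$ are
parallel. Therefore, along any horizontal curve, they induce $\nabla$-parallel
endomorphisms of $TW$. Thus the bundle $Q$ which they span is parallel, $\Ac$ is
the Levi-Civita connection on its frame bundle, and the curvature of $Q$ is $c$
times the triple of K\"ahler forms. This is the quaternion-K\"ahler condition,
also for $n=1$, and $c$ is a universal multiple of $\lambda$
\cite[Ch.~14]{Be}. For $\Hq P^n$, \eqref{cone} is the flat metric on
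$(\Hq^{n+1}\setminus0)/\pm1$, with radius $2\sqrt\rho$, and $c=-4$. Hence
$c=-4\lambda$.
\end{proof}

The metric $G$ blows up where $\Theta$ vanishes, but $\hat G$ does not. This
gives a criterion for completeness.

\begin{lemma}\label{complete}
Let $c=1$ and let the family be regular. Suppose that $W_+=\{\Theta>0\}$ is
connected and relatively compact in $W$, and that $G$ is positive definite at one
point. Then $G$ is a complete Riemannian metric on $W_+$.
\end{lemma}

\begin{proof}
Being nondegenerate, $G$ is positive definite everywhere. We have
$d\log r=d\log\rho-d\log\Theta$, and the two terms are $\hat G$-orthogonal. At
$r=1$, $O=1$, formula \eqref{cone} therefore gives
$$|d\log\Theta|_G^2=1-\Theta\;\hat G^{-1}(dr,dr).$$
The right-hand side is smooth on $W$, so it is bounded on $W_+$. Thus
$\log\Theta$ is a proper function on $W_+$ with bounded gradient, and $G$ is
complete.
\end{proof}

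\section{Flat manifolds\label{flat}}

Let $X=\R^n$ and $M=\cx^n$. For $A\in\operatorname{Hom}(\R^3,\R^n)$ put
\begin{equation}
B_A=\cos\sqrt{cA^TA},\qquad C_A=A\,\frac{\sin\sqrt{cA^TA}}{\sqrt{cA^TA}}.
\label{BC}
\end{equation}
These are entire functions of $(c,A)$, and $B_A^2+cC_A^TC_A=1$. Let
${\mathcal U}$ be the open set of pairs $(c,A)$ for which $D=\bar z\cdot B_Az$ is
positive on $\Cn$. Since $H^1(\cx P^1,{\mathcal O})=0$, for such a pair there is a
unique $f_A:S^2\to\cx^n$ with
$$\bar\partial f_A=C_Az\,\bar\eta/D,\qquad\langle f_A\rangle=0.$$
By uniqueness $f_A(\bar z)=\overline{f_A(z)}$. We obtain a family of lines
$$B=B_A,\qquad f=a+f_A,\qquad p=C_Az,$$
parameterised by $(a,A)$, $a\in\R^n$. We call it the {\em flat family} and denote
its function $\Theta$ by $\Theta_0$. It depends only on $(c,A)$.

For the rest of this section $c=1$, and we write $B,C$ for $B_A,C_A$. Choose an
oriented orthonormal basis of $\R^3$ in which
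$A^TA=\operatorname{diag}(\varphi_j^2)$, with
$\varphi_1\geq\varphi_2\geq\varphi_3\geq0$, and put
$$b_j=\cos\varphi_j,\qquad s_j=\sin\varphi_j,\qquad
w_j=|z_j|^2/|z|^2=(1-v_j^2)/2.$$
Thus $0\leq w_j\leq\frac12$ and $w_1+w_2+w_3=1$.

\begin{lemma}
We have $\Theta_0=\langle P/D_0\rangle$, where $D_0=\sum b_jw_j$ and
$$P=(b_2b_3-s_1^2)w_1+(b_3b_1-s_2^2)w_2+(b_1b_2-s_3^2)w_3.$$
\end{lemma}

\begin{proof}
The component of \eqref{theta} along $\Cn$ is
$$\Theta_0\,\eta=\frac{\bar z\cdot\operatorname{cof}(B)z}{D}\,\eta
+Cz\cdot\partial f,$$
where $\operatorname{cof}(B)$ is the matrix of cofactors. We multiply by
$\bar\eta/|z|^2$ and integrate over $S^2$. Put $\chi=iCv$. By \eqref{dv} and
Stokes' theorem,
$$\int\frac{\bar\eta}{|z|^2}\wedge Cz\cdot\partial f
=\int\bar\partial\chi\wedge\partial f=-\int\partial\chi\wedge\bar\partial f
=-\int\frac{|Cz|^2}{D}\,\frac{\bar\eta\wedge\eta}{|z|^2}.$$
Hence $\Theta_0=\langle\bar z\cdot(\operatorname{cof}(B)-C^TC)z/D\rangle$, as
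claimed.
\end{proof}

\begin{lemma}\label{star}
There is a bounded $O(n)\times SO(3)$-invariant domain
$\Omega\subset\operatorname{Hom}(\R^3,\R^n)$, star-shaped about $0$ and with
smooth boundary, such that:
\begin{itemize}
\item[(1)] at each point of $\bar\Omega$, either $\varphi_1<\pi/2$ or
$(\varphi_1,\varphi_2,\varphi_3)=(\pi/2,0,0)$; in particular $D>0$;
\item[(2)] $\Theta_0>0$ on $\Omega$, while on $\partial\Omega$ the function
$\Theta_0$ vanishes and has negative radial derivative.
\end{itemize}
\end{lemma}

\begin{proof}
Substituting $s_j^2=1-b_j^2$ and differentiating, we find
\begin{multline*}
D_0^2\,\frac{\partial}{\partial b_1}\frac P{D_0}
=(b_1^2+1-b_2b_3)w_1^2+(2b_1b_2+s_2^2)w_1w_2+(2b_1b_3+s_3^2)w_1w_3\\
+(b_3w_2+b_2w_3)(b_2w_2+b_3w_3).
\end{multline*}
This is positive when all $b_j\in(0,1]$, and the same holds for the derivatives in
$b_2$ and $b_3$. Hence, along any ray from the origin, $\Theta_0$ starts at $1$
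and has negative derivative as long as $0<\varphi_1<\pi/2$.

Suppose that $\varphi_2>0$ on the ray. When $\varphi_1=\pi/2$,
$$P=-(1-b_2b_3)w_1-s_2^2w_2-s_3^2w_3,$$
which is negative on all of $S^2$ because $w_1+w_2\geq\frac12$. So $\Theta_0$
becomes negative before $\varphi_1$ reaches $\pi/2$. If instead
$\varphi_2=\varphi_3=0$, then $D_0>0$ for $\varphi_1<\pi$ and $P=b_1D_0$, so
$\Theta_0=\cos\varphi_1$.

In both cases $\Theta_0$ has a first zero on the ray, and this zero is simple. By
the implicit function theorem it depends smoothly on the ray. These zeros bound
the required domain.
\end{proof}

The next proposition is the key to Theorem \ref{main}. It includes the boundary
points.

\begin{proposition}\label{regular}
The flat family is regular at every $(a,A)$ with $A\in\bar\Omega$.
\end{proposition}

\begin{proof}
We show that \eqref{dPhi} is injective at $(a,A,z_0)$. A tangent vector can be
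written as $(\dot a,\dot A,Lz_0)$ with $L\in\R\cdot1\oplus{\mathfrak{so}}(3)$.
The map $\Fr=(B,C):\R^3\to\R^3\oplus\R^n$ is an isometric embedding. Put
$$\delta\Fr=(\delta B,\delta C)=\dot\Fr+\Fr L,\qquad
\psi(z)=\dot a+\dot f_A(z)+\partial f_A(Lz),$$
where a dot denotes the derivative along $\dot A$. The function $\psi$ is defined
on $S^2$ and satisfies $\psi(\bar z)=\overline{\psi(z)}$. The holomorphic vector
field $Lz$ commutes with $\bar\partial$ and does not act on $\bar z$, so
\begin{equation}
\bar\partial\psi=\Bigl(\frac{\delta C\,z}{D}
-\frac{(\bar z\cdot\delta B\,z)\,Cz}{D^2}\Bigr)\bar\eta.\label{psi}
\end{equation}
Suppose that our vector lies in the kernel of \eqref{dPhi}. This means that
$$\delta\Fr\,z_0=0,\qquad\psi(z_0)=0.$$

As $\delta\Fr$ is real, it also annihilates $\bar z_0$. Hence
$\delta\Fr\,z=(v_0\cdot z)\,\nu$, where $v_0=v(z_0)$ and
$\nu=(\nu',\nu'')\in\R^3\oplus\R^n$. The matrix
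$\Fr^T\delta\Fr+\delta\Fr^T\Fr=L+L^T$ is scalar and has rank at most $2$, so it
vanishes. Therefore $L$ is skew and $\Fr^T\nu=0$, that is,
\begin{equation}
B\nu'+C^T\nu''=0.\label{normal}
\end{equation}

The form $\eta/(v_0\cdot z)$ is meromorphic on $\cx P^1$, with simple poles at
$[z_0]$ and $[\bar z_0]$. Since $\psi$ vanishes at both points, Stokes' theorem
gives $\int\bar\partial\psi\wedge\eta/(v_0\cdot z)=0$. By \eqref{psi}, this says
that
$$\sigma\nu''=C\Lambda\nu',\qquad\text{where}\quad
\sigma=\Bigl\langle\frac{|z|^2}{D}\Bigr\rangle>0,\quad
\Lambda=\Bigl\langle\frac{|z|^2\,z\bar z^T}{D^2}\Bigr\rangle.$$
The function $D$ is invariant under the diagonal matrices in $SO(3)$. So $\Lambda$
is diagonal, and its entries $\Lambda_j$ are positive. Substituting in
\eqref{normal}, we obtain
$$(\sigma b_j+s_j^2\Lambda_j)\,\nu_j'=0,\qquad j=1,2,3.$$
On $\bar\Omega$ we have $b_j\geq0$, so all three coefficients are positive. Hence
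$\nu'=0$, then $\nu''=0$, and so $\delta\Fr=0$.

Now $\dot B=-BL$ is symmetric, whence $(b_j+b_k)L_{jk}=0$. By Lemma
\ref{star}(1), $b_j+b_k>0$ for $j\neq k$. Thus $L=0$ and $\dot B=\dot C=0$. We
have $A=C\,e(B)$, where the function $e(\cos\varphi)=\varphi/\sin\varphi$ is
analytic near $[0,1]$, so $\dot A=0$. Finally $\dot a=\psi(z_0)=0$.
\end{proof}

\begin{remark}
For $n=1$, $\Omega$ is the ball of radius $\pi/2$ and $\Theta_0=\cos|A|$. By
Theorem \ref{local}, the resulting manifold $\R\times\Omega$ is hyperbolic
$4$-space, with $SO(3)$ rotating it about a geodesic.
\end{remark}

\section{Curved manifolds\label{curved}}

Let $X'$ be a relatively compact open subset of a real-analytic $(X,g)$; if $X$ is
compact we take $X'=X$. Let ${\mathcal K}\subset{\mathcal U}$ be a compact
$O(n)\times SO(3)$-invariant set. We shall deform the flat lines with
$(c,A)\in{\mathcal K}$ to lines for the magnified metric $\epsilon^{-2}g$.

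Let $u:\R^n\to T_xX$ be an orthonormal frame for $g$, with $x$ in a compact
neighbourhood of $X'$. In the chart
\begin{equation}
a\mapsto\exp_x(\epsilon ua),\label{chart}
\end{equation}
the metric $\epsilon^{-2}g$ has components $g^u_{jk}(\epsilon a)$, where
$g^u_{jk}$ are the components of $g$ in normal coordinates. Fix a ball in $\cx^n$
containing the images of all the $f_A$. For small $|\epsilon|$, uniformly in $u$,
these components are holomorphic on that ball. They depend smoothly on
$(u,\epsilon)$ and are Euclidean at $\epsilon=0$.

In this chart we look for a line with
$$B=B_A(1+Y),\qquad p=C_A(1+Y)z+p',\qquad\langle f\rangle=0.$$
Here $Y$ is a real symmetric trace-free $3\times3$ matrix, and $p'$ is
$L^2$-orthogonal to the holomorphic functions of degree $1$. The unknowns $p'$ and
$f$ are taken in $C^{1,1/2}$, and they commute with conjugation. Let $\Pi$ be the
$L^2$-projection onto the holomorphic functions of degree $2$; the real ones among
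these correspond bijectively to the matrices $Y$, through $z\cdot Yz$. Consider
the system
\begin{equation}
\bar\partial p+h_a(f,p)\frac{\bar\eta}D=0,\qquad
\Pi\bigl(q\cdot q+2ch(f,p)\bigr)=0,\qquad
\bar\partial f-h_p(f,p)\frac{\bar\eta}D=0.\label{system}
\end{equation}
The first and last equations imply that $h(f,p)$ is holomorphic, so
\eqref{system} is equivalent to \eqref{line}.

At $\epsilon=0$ we have the solution $(p',Y,f)=(0,0,f_A)$. Since
$B_A^2+cC_A^TC_A=1$, the linearisation of \eqref{system} at this solution is
triangular with respect to $(\dot p',\dot Y,\dot f)$, with diagonal entries
$$\bar\partial\dot p',\qquad2\,z\cdot\dot Yz,\qquad\bar\partial\dot f.$$
These are isomorphisms onto the corresponding real target spaces, because
$H^1({\mathcal O}(2))=H^1({\mathcal O})=0$ and we have removed the kernels. The
parameters $(u,c,A)$ range over a compact set. By the implicit function theorem,
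for all small $|\epsilon|$ there is a unique solution in a fixed neighbourhood of
the flat one. By elliptic regularity it is smooth in $z$ and in
$(u,c,A,\epsilon)$ jointly.

Uniqueness shows that the construction is equivariant for $O(n)\times SO(3)$. For
$\epsilon>0$ the line in $T^\ast M$ therefore depends only on $c$ and on
$u\circ A\in T_xX\otimes\R^3$. For each $c$ we obtain an $SO(3)$-equivariant
family of lines, parameterised by a subset of $TX'\otimes\R^3$. Its form
$\vartheta$ is invariant under the diagonal action of $SO(3)$. Hence $\Theta$ is
invariant, and $\alpha$ and $F$ transform as vectors.

Near the fibre over $x$ we use coordinates $(a,A)$ on $TX\otimes\R^3$, given by
\eqref{chart} and by radial parallel transport of $u$. The transition map from
the chart centred at $\exp_x(\epsilon ua)$ to the chart \eqref{chart} is smooth
down to $\epsilon=0$, where it becomes translation by $a$. Consequently:

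\begin{lemma}\label{limit}
In the coordinates $(a,A,z)$, the form $\vartheta$ depends smoothly on
$(u,c,\epsilon)$, and at $\epsilon=0$ it is the form of the flat family. \qed
\end{lemma}

Next we compute along the zero section. Let $A_1,A_2,A_3\in\R^n$ be the columns
of $A$.

\begin{lemma}\label{zero}
At $a=0$, $A=0$ we have $\Theta=1$ and
$$F_1=c\,(da\wedge dA_1+dA_2\wedge dA_3),\quad\text{and cyclically,}$$
where the wedge products include the dot product of $\R^n$.
\end{lemma}

\begin{proof}
By uniqueness, the lines with $A=0$ have $B=1$, $p=0$ and $f$ constant. There
$\Theta=1$ and $\alpha=0$, so $F=-d\alpha$. The Hamiltonian $h$ is quadratic in
$p$, and $g^u_{jk}(0)=\delta_{jk}$. So the linearisation of \eqref{system} at such
a line is the same as in the flat case. Using \eqref{dv}, we find that the
differentials along $W$ are
$$dq=0,\qquad dp=dA\,z,\qquad df=da+i\,dA\,v.$$
Restricting $d\vartheta$ to $W\times\{z\}$ gives
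$$d\alpha\cdot z=c\,dp\wedge df=c\,(dA\,z)\wedge(da+i\,dA\,v).$$
It remains to take $z=e_1+ie_2$, $v=e_3$, and cyclic permutations.
\end{proof}

Thus, for $c\neq0$, the metric $G$ equals $|da|^2+|dA|^2$ at points of $X$. It is
positive definite there and induces $\epsilon^{-2}g$ on $X$, and $SO(3)$ rotates
$Q_x$. By Proposition \ref{qk}, on any invariant connected neighbourhood of the
zero section on which the family is regular and $\Theta>0$,
\begin{equation}
\epsilon^2G\ \text{ is a $\lambda$-thickening of $g$, with }\
\lambda=-\frac{c}{4\epsilon^2}.\label{scale}
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Take $c=1$. By Lemma \ref{star} and Proposition \ref{regular}, we can choose
$\delta>0$ so that $D>0$ on $(1+\delta)\bar\Omega$ and the flat family has the
following properties:
\begin{itemize}
\item[(1)] it is regular on $(1+\delta)\bar\Omega$;
\item[(2)] $\Theta>0$ on $(1-\delta)\bar\Omega$, and $\Theta<0$ on
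$(1+\delta)\partial\Omega$;
\item[(3)] the radial derivative of $\Theta$ is negative on
$(1+\delta)\bar\Omega\setminus(1-\delta)\Omega$.
\end{itemize}
Put ${\mathcal K}=\{1\}\times(1+\delta)\bar\Omega$, and let
$W\subset TX\otimes\R^3$ be the bundle with fibre $(1+\delta)\Omega$. Conditions
(1)--(3) are open. The frame bundle of $X$ is compact, and by homogeneity it is
enough to test (1) for $|z|=1$. By Lemma \ref{limit}, there is therefore
$\epsilon_0>0$ such that (1)--(3) hold in every fibre of $W$ for all
$0<\epsilon\leq\epsilon_0$.

For such $\epsilon$, the set $W_+=\{\Theta>0\}$ is relatively compact in $W$. It
is the region under the graph of a smooth positive invariant function on the unit
sphere bundle of $TX\otimes\R^3$. Hence it is connected and equivariantly
diffeomorphic to $TX\otimes\R^3$. By Lemma \ref{complete}, $G$ is a complete
Riemannian metric on $W_+$. In view of \eqref{scale}, the theorem holds with
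$\lambda_0=-1/(4\epsilon_0^2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{topology}]
Choose a real-analytic metric on the given manifold which is not locally
symmetric, and apply Theorem \ref{main}. As a fixed point set, $X$ is totally
geodesic, so the thickening is not locally symmetric either. A
quaternion-K\"ahler manifold of nonzero scalar curvature is locally irreducible
\cite[Ch.~14]{Be}, and Berger's classification leaves only the holonomy group
$Sp(n)Sp(1)$. For $n\geq4$, every finitely presented group is the fundamental
group of a closed $n$-manifold.
\end{proof}

The same family of lines gives the local existence statement.

\begin{proposition}\label{exist}
For $\lambda$ in any bounded interval, a connected $X'$ has $\lambda$-thickenings
defined on a fixed neighbourhood of the zero section of $TX'\otimes\R^3$ and
depending smoothly on $\lambda$.
\end{proposition}

\begin{proof}
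Take ${\mathcal K}=[-1,1]\times\{|A|\leq1\}$, and fix $\epsilon$ so small that
$-c/(4\epsilon^2)$ covers the given interval. At $c=0$ the middle equation of
\eqref{system} forces $Y=0$. Then $\vartheta=\eta$, that is, $\Theta=1$ and
$\alpha=0$. It follows that $\alpha/c$ and $\omega=F/c$ extend smoothly across
$c=0$, and that $\omega$ is exact at $c=0$.

By Lemma \ref{zero} there is an invariant neighbourhood of the zero section,
independent of $c$, on which $\Theta>0$ and all nonzero real combinations of the
$\omega_j$ are nondegenerate. For $c\neq0$ the family is regular there, and
\eqref{scale} applies. The rank condition in the definition of a triple is closed.
So at $c=0$ the $\omega_j$ are a closed triple, that is, a hyperk\"ahler
structure, and its metric is the limit of the others.
\end{proof}

\section{Uniqueness\label{unique}}

Let $W$ be a $\lambda$-thickening and $x\in X$. The group $SO(3)$ acts on $Q_x$ by
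rotations, which identifies $Q_x$ with $\operatorname{Im}\Hq$. The map
$T_xX\otimes\Hq\to T_xW$ is equivariant and nonzero on each irreducible summand.
Hence it is an isomorphism, and it is easily seen to be isometric. In the usual
notation $T_xW\otimes\cx=H\otimes E$ we therefore have
$$E=H\otimes T,\qquad T=T_xX\otimes\cx,$$
where $SU(2)$ acts on both copies of $H=\cx^2$, and $T\subset H\otimes H\otimes T$
is the invariant part.

We use the following standard facts \cite{Sa,Be}. The curvature is
$R=\lambda R_0+R_1$. Here $R_0$ is parallel and has the algebraic form of the
curvature of $\Hq P^n$, while
$$R_1(h_1e_1,\dots,h_4e_4)
=\varepsilon(h_1,h_2)\,\varepsilon(h_3,h_4)\,\Psi(e_1,\dots,e_4),
\qquad\Psi\in S^4E^\ast,$$
with $\varepsilon$ the symplectic form of $H$. The second Bianchi identity says
that $\nabla\Psi\in H^\ast\otimes S^5E^\ast$. Being Einstein, $G$ is
real-analytic in normal coordinates \cite{DK}.

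\begin{proposition}\label{jets}
The tensors $\nabla^kR$ of $W$ at $x$ are determined by $\lambda$ and by the
corresponding tensors of $(X,g)$.
\end{proposition}

\begin{proof}
Consider $\lambda$-thickenings of two metrics $g,g'$ which agree at $x$, and
identify their tangent spaces at $x$ as above. Suppose that their tensors
$\nabla^jR$ agree at $x$ for $j<k$. Let $\Delta_k$ be the difference of their
tensors $\nabla^k\Psi$. By the Ricci identities, $\Delta_k$ is symmetric in its
$k$ derivative arguments. By the Bianchi identity it is then symmetric in all its
$E$-arguments, and hence also in its $H$-arguments. It is invariant under $SU(2)$,
so it belongs to
$${\mathcal W}_k=\bigl(S^kH^\ast\otimes S^{k+4}(H\otimes T)^\ast\bigr)^{SU(2)}.$$
Cauchy's formula gives
$$S^{k+4}(H\otimes T)^\ast=\bigoplus_j
S^{k+4-2j}H^\ast\otimes S_{(k+4-j,\,j)}T^\ast,$$
where $S_{(\cdot,\cdot)}$ denotes a Schur functor. Only $j=2$ contributes. Thus
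${\mathcal W}_k\simeq S_{(k+2,2)}T^\ast$, which is an irreducible $GL(T)$-module
if $n\geq2$ and zero if $n=1$.

Restricting all the arguments of the associated $(k+4)$-tensor to $T$ defines a
$GL(T)$-equivariant map $r_k:{\mathcal W}_k\to(T^\ast)^{\otimes(k+4)}$. Since $X$
is totally geodesic,
$$r_k(\Delta_k)=\nabla^kR^g-\nabla^kR^{g'}.$$
The proposition therefore follows by induction, once we know that every $r_k$ is
injective.

We prove this by induction as well, for $n\geq2$. Suppose that $r_j$ is injective
for $j<k$. Near $0\in\R^n$ take $g$ Euclidean and $g'=g+x_1^{k+2}dx_2^2$. Their
tensors $\nabla^jR$ agree at $0$ for $j<k$, but not for $j=k$. Both metrics have
thickenings, by Proposition \ref{exist}, and by the inductive hypothesis the
tensors $\nabla^jR$ of these agree for $j<k$. So $\Delta_k$ is defined and
$r_k(\Delta_k)\neq0$. As ${\mathcal W}_k$ is irreducible, $r_k$ is injective.
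\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
If a thickening exists, then $X$ is a totally geodesic submanifold of a
real-analytic Riemannian manifold, and so is real-analytic itself.

Let $W,W'$ be two $\lambda$-thickenings. By Proposition \ref{jets} and
analyticity, $\exp'_x\circ\exp_x^{-1}$ is an isometry near $x$
\cite[Ch.~VI, \S7]{KN}. It is equivariant, it is the identity on $X$, and it
preserves the parallel bundles $Q$. Its differential at nearby points of $X$ is
therefore the canonical identification through $TX\otimes\Hq$. Hence all these
local isometries coincide with the map induced by the two normal exponential maps
on $TX\otimes\operatorname{Im}\Hq$. This proves uniqueness.

For existence, pull the metrics of Proposition \ref{exist} back by their normal
exponential maps. By uniqueness, their germs along the zero section agree on
overlaps. They therefore patch together on an invariant neighbourhood of $X$.
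\end{proof}

In particular, our $0$-thickening is the metric of Theorem \ref{old}. The
argument also applies without a metric. Recall from \cite{Bi} that every
real-analytic torsion-free connection on $X$ is the restriction of the Obata
connection of a hypercomplex $4n$-manifold, with an action of $SO(3)$ which fixes
$X$ and rotates the complex structures.

\begin{proposition}
A hypercomplex $4n$-manifold with an action of $SO(3)$ which rotates the complex
structures and has an $n$-dimensional fixed component $X$ is, near $X$,
equivariantly isomorphic to the one constructed in \cite{Bi} from the restriction
of its Obata connection to $X$.
\end{proposition}

\begin{proof}
The Obata connection is real-analytic, by the twistor correspondence. Its
curvature lies in $S^3E^\ast\otimes E$, and the derivative of the curvature lies
in $H^\ast\otimes S^4E^\ast\otimes E$. So the preceding proofs apply, with
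$${\mathcal W}_k=\bigl(S^kH^\ast\otimes S^{k+3}E^\ast\otimes E\bigr)^{SU(2)}
\simeq\bigl(S_{(k+2,1)}T^\ast\oplus S_{(k+1,2)}T^\ast\bigr)\otimes T,$$
the second summand being absent for $k=0$. Only the injectivity of $r_k$ needs a
new argument.

Consider the torsion-free connections on $\R^n$ whose Christoffel symbols $\Gamma$
are homogeneous polynomials of degree $k+1$ with $\Gamma_x(x,x)=0$. By Pieri's
rule they form a space of dimension $\dim{\mathcal W}_k$. They have
$\nabla^jR(0)=0$ for $j<k$, and $\nabla^kR(0)$ depends linearly on $\Gamma$. This
dependence is injective: if $\nabla^kR(0)=0$, then the coefficients of $\Gamma$
are symmetric in all lower indices, and $\Gamma_x(x,x)=0$ forces $\Gamma=0$. By
the existence theorem of \cite{Bi} and the inductive hypothesis, the image of
$r_k$ contains all these tensors $\nabla^kR(0)$. Hence $r_k$ is injective.
\end{proof}

\section{An obstruction to completeness}

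Let $W$ be a complete $\lambda$-thickening of a compact $(X,g)$, with
$\lambda\leq0$, and put $\kappa=2\sqrt{-\lambda}$. Let $L$ be the simply connected
$4$-dimensional space form of curvature $-\kappa^2$, with $SO(3)$ rotating it
about a geodesic. This is a $\lambda$-thickening of $\R$.

\begin{lemma}\label{leaf}
Every unit speed geodesic $\gamma:\R\to X$ extends to an equivariant, totally
geodesic, quaternionic isometric immersion $\iota_\gamma:L\to W$.
\end{lemma}

\begin{proof}
Let $x=\gamma(0)$ and $e=\dot\gamma(0)$. We claim that every $\nabla^kR$ preserves
the subspace $\Hq e\subset T_xW$. The tensor $R_0$ does so. Suppose that the claim
holds in orders below $k$, and consider the component of $\nabla^kR_1$ with its
last argument in $(\Hq e)^\perp$ and all the others in $\Hq e$. By the Ricci
identities and the inductive hypothesis, it is symmetric in the derivative
arguments. As in Proposition \ref{jets}, it is therefore an $SU(2)$-invariant
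element of
$$S^kH^\ast\otimes S^{k+3}(H\otimes e)^\ast\otimes(H\otimes e^\perp)^\ast.$$
Since $S^{k+3}H\otimes H=S^{k+4}H\oplus S^{k+2}H$, it vanishes. This proves the
claim.

By analyticity, $R$ preserves the parallel translates of $\Hq e$ along geodesics
tangent to $\Hq e$. By Cartan's criterion \cite{BCO}, $\exp_x(\Hq e)$ is then
totally geodesic near $x$. It is invariant and quaternionic, so it is a
$\lambda$-thickening of a segment of $\gamma$. By Theorem \ref{local} it is a
piece of $L$. The exponential map of $L$ is a diffeomorphism and $W$ is complete.
So the inclusion of this piece extends to a real-analytic map $L\to W$, which has
the stated properties by analytic continuation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Fix a circle in $SO(3)$, and let $S$ be the component of its fixed point set which
contains $X$. This is a totally geodesic submanifold of dimension $2n$. The circle
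rotates $Q|_S$ about a parallel unit section $I$, which makes $S$ a K\"ahler
manifold.

The fixed plane of the circle in $L$ is the strip $|y|<r=\pi/(2\kappa)$ in the
plane of $s+iy$, with the metric $(ds^2+dy^2)/\cos^2\kappa y$. Each
$\iota_\gamma$ maps this strip holomorphically into $S$. Put
$t(y)=\int_0^y dy'/\cos\kappa y'$, and define a smooth map on the tube of radius
$r$ by
$$\Xi:T^rX\to S,\qquad\Xi(ye)=\exp\bigl(t(y)Ie\bigr),\quad|e|=1.$$
Then $\Xi(y\dot\gamma(s))=\iota_\gamma(s+iy)$. If $\Xi$ is a local
diffeomorphism, it therefore pulls the complex structure of $S$ back to an adapted
one.

The map $\Xi$ is certainly a local diffeomorphism near the zero section. Let
$K_1,K_2,K_3$ be the standard Killing fields of the action, and let
$N=\sum|K_j|^2$. The field
$\operatorname{grad}N=-2\sum\nabla_{K_j}K_j$ is tangent to every invariant totally
geodesic submanifold. Along $\iota_\gamma$ it thus agrees with the corresponding
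field on $L$. On $L$ we have $N=2\kappa^{-2}\sinh^2\kappa t$ (or $2t^2$ if
$\kappa=0$), where $t$ is the distance from the axis.

It follows that the curves $t\mapsto\exp(tIe)$, $t>0$, are integral curves of
$\operatorname{grad}N$, up to a change of parameter which does not depend on $e$.
For fixed $t>0$, the map $e\mapsto\exp(tIe)$ on the unit sphere bundle is
therefore the same map for a small $t$, followed by a flow of
$\operatorname{grad}N$. Hence it is an immersion. Its image lies in a level set of
$N$, to which the $t$-derivative is transverse. So $\Xi$ is a local diffeomorphism
everywhere.

Lempert and Sz\H{o}ke \cite{LSz} proved that, if the adapted complex structure
exists on $T^rX$, then the sectional curvatures of $g$ are at least
$-\pi^2/(4r^2)$. In our case this number is $4\lambda$.

Equality holds for flat tori when $\lambda=0$. For $\lambda<0$, consider the
symmetric space $SO_0(4,n)/SO(4)\times SO(n)$ with the action of
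$SO(3)\subset SO(4)$. It is a complete thickening of the real hyperbolic space
$SO_0(1,n)/SO(n)$. In its tangent space $\R^4\otimes\R^n$, the subspace
$\R\otimes\R^n$ has the same curvature as the quaternionic line $\R^4\otimes\R$,
namely $4\lambda$. Dividing by a torsion-free cocompact lattice in $SO_0(1,n)$
gives a compact $X$ for which the bound is attained.
\end{proof}

\end{document}
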